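# Undecidability for Components of Essential Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that there is a closed hyperbolic 3-manifold in which no algorithm decides whether two homology classes are represented by disjoint surfaces. We also construct one in which no algorithm decides whether the genera of the components of some essential surface satisfy a given linear condition.

**Contents.** 1. Introduction · 2. Background and Conventions · 3. Hidden Conjugators · 4. Connecting Groups to 3-Manifolds · 5. Trees of Pairings · 6. Curves and Dual Arcs · 7. Connecting Arcs to Genus · 8. Appendix

## 1. Introduction

The essential surfaces in a closed hyperbolic 3-manifold $M$ are integral points of its *measured lamination space* $\mathcal{ML}(M)$, which is covered by finitely many rational polyhedral cones [Oe2]. Euler characteristic is linear on these cones. Using this, Dunfield, Garoufalidis and Rubinstein [DGR] showed that the count of essential surfaces by Euler characteristic is eventually a computable quasi-polynomial, provided $M$ has no nonorientable essential surface. Ellefsen [El] identified its growth exponent with $\dim\mathcal{ML}(M)$.

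These counts do not see how a surface falls into components. One would like to count surfaces of each topological type, as Mirzakhani [Mi] did for multicurves. The main obstacle is the following.

> **Problem ([DGR, §1]).** Determine which lattice points in these cones represent connected surfaces.

The components of a single lattice point can be found in polynomial time [AHT]. Whole cones have been handled in particular manifolds [Bas, Le], and Lee [Le] gives a procedure that attempts the general case. We show that the component structure is undecidable in general, for both basic invariants of a component: its homology class and its genus.

> **Theorem 7.3.**
> 1. For every recursively enumerable set $S\subseteq\mathbb Z$ there are a closed orientable hyperbolic 3-manifold $M$ and classes $\alpha,\beta,\delta\in H_2(M;\mathbb Z)$ such that $\alpha+n\delta$ and $\beta$ are represented by disjoint embedded surfaces iff $n\in S$. In particular, there is a fixed $M$ in which no algorithm decides whether two classes have disjoint representatives.
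> 2. There are a closed orientable hyperbolic 3-manifold $M$ and an integer $k$ for which no algorithm decides, given a system of linear inequalities and congruences in $g_1,\dots,g_k$, whether $M$ contains an essential surface with $k$ components whose genera satisfy it.

By contrast, one can decide whether $M$ contains *some* pair of disjoint, homologically independent surfaces, since the largest rank of a free quotient of $\pi_1M$ is computable [Ra]. Also, the least complexity of a representative of a single class is its Thurston norm, which grows linearly. For two classes we get the following.

> **Corollary 1.1.** There is a closed hyperbolic 3-manifold in which no computable function of $(\alpha,\beta)$ bounds the least value of $-\chi$ among essential surfaces that split into representatives of $\alpha$ and $\beta$, over the pairs for which such a surface exists.

The proof of (2) also shows that the Problem has no general algorithmic solution, in the following sense.

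> **Corollary 1.2.** There is a branched surface in a closed hyperbolic 3-manifold, carrying only essential surfaces, for which no algorithm decides whether a given system of linear inequalities and congruences on the weights is satisfied by a connected surface.

The closest earlier work to (1) is by Büchi and Senger [BS] and Ciobanu and Garreta [CG]. They encode multiplication by commuting elements of free monoids and groups with constraints on abelianizations, and Lemma 3.1 is a form of their argument. Their unknown integers are exponent sums. In our problem *every* exponent sum is prescribed, so the unknowns must be hidden elsewhere, and this is the main new step. Gray and Levine [GL] prove undecidability for equations in certain Seifert manifold groups.

The closest work to (2) is the recent proof that word equations with length constraints are undecidable [WE], which uses the lengths produced by repeating a cycle of Nielsen moves. Section 5 is similar in spirit. We give a full proof there because we need connectedness of a graph rather than solvability of an equation. Its graphs are integral versions of the systems behind the Rauzy gasket [AR, Lev, CMR]. Defining squares from divisibility and a growth bound goes back to Kosovskii [Ko].

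## 2. Background and Conventions

All 3-manifolds are compact and orientable. Surfaces in them are closed, orientable and embedded, but may be disconnected and may have parallel components. A surface is *incompressible* if its components are $\pi_1$-injective and not spheres. In a closed manifold we also call it *essential*. We let $0\in\mathbb N$.

**2.1. Diophantine Sets and Linear Conditions.** By the Davis–Putnam–Robinson–Matiyasevich (DPRM) theorem [Ma], every recursively enumerable subset of $\mathbb Z$ is the set of $n$ for which a fixed polynomial equation $p(n,x_1,\dots,x_m)=0$ is solvable in $\mathbb Z$. The same holds over $\mathbb N$. Some such sets are not recursive.

A *linear condition* is a finite system of linear inequalities and congruences with integer coefficients. A *semilinear set* is a finite union of solution sets of linear conditions. By Presburger's theorem, semilinear sets are effectively closed under Boolean operations and under images and preimages by integral affine maps.

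> **Definition (wild).** A set $D\subseteq\mathbb Z^k$ is *wild* if no algorithm decides whether a given linear condition has a solution in $D$.

Two properties follow directly.

- **(W1)** If a finite union is wild, so is one of its members.
- **(W2)** If $\Lambda\cap f^{-1}(D)$ is wild, with $\Lambda$ semilinear and $f$ integral affine, then $D$ is wild.

**2.2. Free Quotients.** Let $\mathbb F=\langle a,b\rangle$ be free, with lower central series $\gamma_k$. Put $\widehat{\mathbb F}=\varprojlim\mathbb F/\gamma_k$, and let $\operatorname{ab}\colon\widehat{\mathbb F}\to\mathbb F/\gamma_2=\mathbb Z^2$ be the projection. A homomorphism $\theta\colon G\to\mathbb Z^2$ *lifts* to $\mathbb F$ or $\widehat{\mathbb F}$ if $\theta=\operatorname{ab}\circ\rho$ for a homomorphism $\rho$ into that group. The following is standard.

> **Lemma 2.1.** Let $M$ be closed, and let $\theta\colon\pi_1M\to\mathbb Z^2$ record intersection numbers with $\alpha,\beta\in H_2(M;\mathbb Z)$. Then $\alpha$ and $\beta$ have disjoint representatives iff $\theta$ lifts to $\mathbb F$. If $M$ is irreducible, their union can be taken essential or empty.

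*Proof.* Product neighborhoods of disjoint oriented surfaces define a map to $S^1\vee S^1$ that induces a lift. Conversely, realize a lift by such a map and take the preimage of a regular value in each circle. Compressing the union and discarding spheres changes neither class. ∎

**2.3. Hyperbolic Manifolds.** We use four known results.

> **([Ru, Theorem 2.6])** For every closed 3-manifold $M_0$ there are a closed hyperbolic 3-manifold $M$ and a map $M\to M_0$ inducing isomorphisms on integral homology.

The map comes from Ruberman's invertible homology cobordism.

> **([St])** A group homomorphism that is an isomorphism on $H_1$ and onto on $H_2$ induces isomorphisms of the quotients by $\gamma_k$ for every $k$.

> **([FMP])** For each $g\ge2$ there is a hyperbolic 3-manifold $X_g$ with connected totally geodesic boundary of genus $g$ and an ideal triangulation with one edge.

A closed normal surface in this triangulation meets all six edges of a tetrahedron equally often. Comparing sums over pairs of opposite edges shows that it has no quadrilaterals. Hence every incompressible surface in $X_g$ is $\partial$-parallel.

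> **(Barrier surfaces, [Ba]; see also [Li])** Let $M_1,M_2$ be irreducible with incompressible boundary, neither an $I$-bundle. Let $S_i\subseteq\partial M_i$ be components of the same genus, at least $2$. For every $g_0$ there is a gluing $S_1\to S_2$ such that every connected incompressible surface of genus at most $g_0$ in the result can be isotoped off the gluing surface.

## 3. Hidden Conjugators

Fix a recursively enumerable $S\subseteq\mathbb Z$. We first encode $S$ by equations in which only some unknowns have prescribed abelianization.

A *plane group* is a group with a homomorphism $h$ to $\mathbb Z^2$ that sends commuting elements to parallel (linearly dependent) vectors. An example is $(\mathbb F,\operatorname{ab})$. A *system* consists of finitely many unknowns, equations $uv=w$, and prescriptions $h(u)=c$.

> **Lemma 3.1.** There is a system $\mathcal S_n$, depending on $n$ only through one prescription $h(u)=(n,0)$, that is solvable in $\mathbb F$ if $n\in S$ and in no plane group if $n\notin S$.

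*Proof.* By DPRM, $n\in S$ iff a finite list of equations of the forms $x=1$, $x+y=z$ and $xy=z$, together with $x_0=n$, is solvable in $\mathbb Z$.

Represent $x$ by the vector $(x,0)$, that is, by an unknown vector parallel to $(1,0)$. The vector $(0,y)$ is the unique vector parallel to $(0,1)$ whose sum with $(y,0)$ is parallel to $(1,1)$. Finally, $xy=z$ iff $(x,1)$ is parallel to $(z,y)$. We obtain an equivalent list of conditions on vectors $h_i\in\mathbb Z^2$, of the forms $h_i=c$, $h_i+h_j=h_k$ and $h_i\parallel h_j$.

Take an unknown $u_i$ for each $h_i$. Replace the three kinds of condition by
$$h(u_i)=c,\qquad u_iu_j=su_k,\qquad (su_i)(s'u_j)=(s'u_j)(su_i),$$
where $s,s'$ are new unknowns each time, with $h(s)=h(s')=0$. Further unknowns put these equations in the form $uv=w$.

A solution in a plane group gives a solution in vectors. Conversely, given the vectors, choose any $u_i\in\mathbb F$ above $h_i$. Parallel vectors are multiples of a common vector, so $su_i$ and $s'u_j$ can be chosen to be powers of a common element. ∎

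We now replace each unknown $u$ by the pair $(uau^{-1},ubu^{-1})$, whose abelianization is known. We must force such pairs to be conjugate without naming the conjugator, and we do this with traces.

Define $\sigma\colon\mathbb F\to SL_2(\mathbb Z[[\varepsilon]])$ by $\sigma(a)=I+\varepsilon E_{12}$ and $\sigma(b)=I+\varepsilon E_{21}$. Since $\sigma(\gamma_k)\equiv I \bmod \varepsilon^k$, it extends to $\widehat{\mathbb F}$. If $\operatorname{ab}(x)=(p,q)$, then
$$\sigma(x)\equiv I+\varepsilon(pE_{12}+qE_{21})\pmod{\varepsilon^2}.\tag{1}$$
A *frame* is a pair in $SL_2(\mathbb Z[[\varepsilon]])$ congruent to $(\sigma(a),\sigma(b))$ modulo $\varepsilon^2$.

Put $\mathbb K=\mathbb Q((\varepsilon))$. Let $\mathcal V\subset PGL_2(\mathbb K)$ consist of the classes of matrices $I+\varepsilon U_1+O(\varepsilon^2)$ for which $U_1$ has integer off-diagonal entries, and let $h=((U_1)_{12},(U_1)_{21})$. The appendix proves two facts.

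- There is a finite set $\Omega$ of words in the commutator subgroup of the free group of rank four such that two pairs of frames with equal traces on $\Omega$ are conjugate over $\mathbb K$. Only scalars commute with a frame (Claim 8.1).
- The group $(\mathcal V,h)$ is a plane group, and it contains every element conjugating one frame to another (Claim 8.2).

> **Theorem 3.2.** There are a finitely presented group $G$, an element $a_0\in G$, and homomorphisms $\theta_n=\theta_0+n(\delta,0)\colon G\to\mathbb Z^2$ with $\theta_n(a_0)=(1,0)$, such that $\theta_n$ lifts to $\mathbb F$ if $n\in S$ and does not lift to $\widehat{\mathbb F}$ if $n\notin S$.

*Proof.* We list generators, each with a label in $\mathbb Z^2$, and relations.

Take a pair of generators $P_0=(a_0,b_0)$, and a pair $P_u$ for each unknown $u$ of $\mathcal S_n$. Each pair has labels $(1,0),(0,1)$. For each prescription $h(u)=c$, add a generator $z_u$ with label $c$ and the relations $P_u=z_uP_0z_u^{-1}$.

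To *tie* two quadruples $X,X'$ of generators, do the following for each $\omega\in\Omega$. Put $y=\omega(X)$ and $y'=\omega(X')$. Add new generators $y_1,y_2,s_\pm,t_\pm,r$ with label $0$, and the five relations
$$y_1^{\pm1}a_0=s_\pm\,(y^{\pm1}a_0)\,s_\pm^{-1},\qquad y_2^{\pm1}b_0=t_\pm\,(y_1^{\pm1}b_0)\,t_\pm^{-1},\qquad y'=ry_2r^{-1}.\tag{2}$$
Tie $(P_0,P_0)$ to $(P_u,P_u)$ for each unknown $u$. Tie $(P_0,P_v)$ to $(P_u,P_w)$ for each equation $uv=w$.

This defines $G$, independently of $n$. The labels respect every relation, so they define homomorphisms $\theta_n$ of the stated form.

Suppose $n\in S$, and take a solution of $\mathcal S_n$ in $\mathbb F$. Set $P_0=(a,b)$, $P_u=uP_0u^{-1}$ and $z_u=u$. In each tie we then have $y'=uyu^{-1}$. Write $u=rb^qa^p$ with $\operatorname{ab}(r)=0$, and set
$$y_1=a^pya^{-p},\qquad y_2=b^qy_1b^{-q},\qquad s_\pm=a^p(y^{\pm1}a)^{-p},\qquad t_\pm=b^q(y_1^{\pm1}b)^{-q}.$$
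These elements satisfy (2), and they have zero abelianization because $y$ does. Thus $\theta_n$ lifts to $\mathbb F$.

Conversely, suppose $\theta_n$ lifts to $\widehat{\mathbb F}$. Compose with $\sigma$ and regard the generators as matrices. By (1), $P_0$ and every $P_u$ are frames. In $SL_2$ we have
$$\operatorname{tr}(YA)+\operatorname{tr}(Y^{-1}A)=\operatorname{tr}Y\operatorname{tr}A,$$
and $\operatorname{tr}a_0\equiv\operatorname{tr}b_0\equiv2\bmod\varepsilon$. So (2) gives $\operatorname{tr}y=\operatorname{tr}y_1=\operatorname{tr}y_2=\operatorname{tr}y'$. Tied quadruples are therefore conjugate.

In particular, a unique $U_u\in PGL_2(\mathbb K)$ conjugates $P_0$ to $P_u$, and it lies in $\mathcal V$. For an equation $uv=w$, the element conjugating $(P_0,P_v)$ to $(P_u,P_w)$ must be $U_u$, so $U_uU_v=U_w$. For a prescription $h(u)=c$, the element $U_u$ is the class of $z_u$, so $h(U_u)=c$ by (1). Thus $\mathcal S_n$ is solvable in $\mathcal V$, and $n\in S$. ∎

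## 4. Connecting Groups to 3-Manifolds

The group $G$ need not be a 3-manifold group. We impose its relations with a piece that forces a whole boundary torus to die.

Let $P$ be a pair of pants, so that $\pi_1(P\times S^1)=\langle x,y\rangle\times\langle f\rangle$, where $x,y$ are two of the oriented boundary curves. Glue the torus $\langle x,f\rangle$ to the torus $\langle y,f\rangle$ by $x\mapsto f$, $f\mapsto y$. This map reverses orientation, so the result is an orientable manifold $Y$ with one boundary torus. Its group has a stable letter $t$ with $txt^{-1}=f$ and $tft^{-1}=y$.

> **Lemma 4.1.** If $\rho\colon\pi_1Y\to\widehat{\mathbb F}$ has $\operatorname{ab}\rho(f)=0$ and $\operatorname{ab}\rho(t)\ne0$, then $\rho$ kills $\pi_1(P\times S^1)$, and hence $\pi_1\partial Y$.

*Proof.* The element $f$ commutes with $y=tft^{-1}$, so $[f,[t,f]]=1$. Suppose $\rho(f)\ne1$. In the free Lie ring $\bigoplus_k\gamma_k/\gamma_{k+1}$, the element $\rho(f)$ has a leading term $\xi$ of degree at least $2$, and $\rho(t)$ has a leading term $\eta$ of degree $1$.

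Commuting elements of a free Lie ring are linearly dependent, so nonzero homogeneous elements of different degrees never commute. Hence $[\xi,[\eta,\xi]]\ne0$, contradicting $[f,[t,f]]=1$. So $\rho$ kills $f$, and with it the conjugates $x$ and $y$. ∎

> **Theorem 4.2.** There are a closed hyperbolic 3-manifold $M$ and a homomorphism $\phi\colon\pi_1M\to G$ such that $\theta_n\phi$ lifts to $\mathbb F$ iff $n\in S$.

*Proof.* Take a connected sum of copies of $S^1\times S^2$, one for each generator of $G$. Choose disjoint knots representing the relators, and let $E$ be their exterior. Then $G$ is the quotient of $\pi_1E$ by the normal closure of its peripheral subgroups. Glue a copy of $Y$ to each boundary torus to obtain a closed manifold $M_0$.

Define $\phi_0\colon\pi_1M_0\to G$ to be the quotient map on $\pi_1E$. On each copy of $\pi_1Y$, let it kill $\pi_1(P\times S^1)$ and send $t$ to $a_0$. These definitions agree on the tori.

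Let $M\to M_0$ be given by Ruberman's theorem, and let $\phi$ be the composite $\pi_1M\to\pi_1M_0\to G$. If $n\in S$, then $\theta_n$ lifts to $\mathbb F$, and so does $\theta_n\phi$.

Conversely, suppose $\theta_n\phi$ lifts to $\mathbb F$. The second homology of a space surjects onto that of its fundamental group, so Stallings' theorem applies to $\pi_1M\to\pi_1M_0$. The maps $\pi_1M\to\mathbb F/\gamma_k$ therefore come from unique, compatible maps on $\pi_1M_0$. Together these lift $\theta_n\phi_0$ to $\widehat{\mathbb F}$.

By Lemma 4.1 this lift kills every torus of $\partial E$. Its restriction to $\pi_1E$ thus descends to a lift of $\theta_n$ to $\widehat{\mathbb F}$, and $n\in S$ by Theorem 3.2. ∎

## 5. Trees of Pairings

We now turn to genus, beginning with the interval pairings of [AHT]. Intervals in this section consist of integers. A *pairing* on $[0,L)$ is a triple $(c,c',w)\in\mathbb N^3$ with $c+w\le L$ and $c'+w\le L$. It contributes $w$ edges, joining $c+i$ to $c'+i$ for $0\le i<w$. A list of pairings thus defines a graph on $[0,L)$, possibly with loops and multiple edges.

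> **Definition (arboreal).** A set $D\subseteq\mathbb N^m$ is *arboreal* if there are a number $k$ and a semilinear set of tuples $(x;\,L;\,k\text{ pairings on }[0,L))$ such that $x\in D$ iff the graph of some tuple over $x$ is a tree.

Semilinear sets are arboreal, and arboreal sets are closed under projections and affine substitutions. They are also closed under intersection: place the two intervals side by side and join them by one edge.

> **Lemma 5.1.** The set $\{(x,y): x\ge2,\ x\mid y\}$ is arboreal.

*Proof.* On $[0,x+y)$, join $i$ to $i+x$ for $i<y$. This gives one path for each residue modulo $x$. Joining $i$ to $i+1$ for $1\le i\le x-2$ merges the nonzero residues into one tree. A final edge from $1$ to $y$ makes the whole graph a tree iff $x\mid y$. ∎

To pass from divisibility to multiplication we need a nonlinear upper bound. It will come from the norm in the cubic ring $\mathbb Z[\tau]$, where $\tau^3=\tau^2+\tau+1$. Identify $q=q_1+q_2\tau+q_3\tau^2$ with $(q_1,q_2,q_3)$, so that
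$$\tau q=(q_3,\ q_1+q_3,\ q_2+q_3).$$
Call $q$ *positive* if all three coordinates are positive. Multiplication by $\tau$ or by a positive element preserves positivity. Write $q^+$ for the real embedding and $q^-$ for a complex one, so the norm is $\operatorname{Nm}q=q^+|q^-|^2$. We have $\tau^+>1$ and $\operatorname{Nm}\tau=1$. By Perron–Frobenius, if $q^+>0$ then $\tau^nq/(\tau^+)^n$ converges to a positive vector.

For positive $q$ and $L\ge0$, let $\Gamma(q,L)$ be the graph on $[0,L)$ with an edge from $x$ to $x+q_i$ for each $i$ and each $x$ with $x+q_i<L$. Its *defect* is $q_1+q_2+q_3-2L$.

> **Lemma 5.2.** Sliding edges and removing leaves turns $\Gamma(\tau q,L+q_3)$ into $\Gamma(q,L)$ together with the isolated vertices $[L,q_3)$. The two graphs have the same defect.

*Proof.* For $i=1,2$, slide the upper end of each edge of length $q_i+q_3$ down the edge of length $q_3$ ending there. This produces exactly the edges of length $q_i$ in $[0,L)$. A vertex $z\ge L$ is now a leaf if $z\ge q_3$ and is isolated otherwise. The claim about defects is a direct calculation. ∎

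Write $\Theta(p,d)$ if $p$ is positive and some $\Gamma(p,L)$ of defect at most $d$ becomes a tree after adding five pairings. This relation is arboreal. Let $O\subset\mathbb R^3$ be the open cone of positive vectors with $q_3>2(q_1+q_2)$.

> **Lemma 5.3.** Let $q\in\mathbb Z[\tau]$ be positive.
> 1. If $n\ge1$ and $d\ge q_1+q_2+q_3$, then $\Theta(\tau^nq,d)$.
> 2. If $q\in O$, $n\ge0$ and $\Theta(\tau^nq,d)$, then $q_3<2d$.

*Proof.* (1) Start from the empty graph $\Gamma(q,0)$ and apply Lemma 5.2 $n$ times. Each step changes $(L-q_1,L-q_2,L-q_3)$ to $(L,L-q_1,L-q_2)$, so isolated vertices arise only in the first three steps. The result is a forest of defect $q_1+q_2+q_3$ in which a union of at most three intervals meets each component exactly once. Three pairings that translate by $1$, and two single edges, make it a tree.

(2) We may assume $d\le q_3$. Suppose $p=\tau^jq$ with $j\ge1$, and $\Gamma(p,L)$ is a forest of defect at most $d$. Since $p_2\ge p_1$ and $p_3\ge q_3\ge d$, we have $L\ge p_1$. By Lemma 5.2, $\Gamma(\tau^{j-1}q,L-p_1)$ is a forest of the same defect.

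By induction, some $\Gamma(q,L)$ is a forest of defect at most $d$. If $L\ge q_1+q_2$, it would have at least $(L-q_1)+(L-q_2)\ge L$ edges, which is impossible. So $L<q_1+q_2$, and $d>q_3-q_1-q_2>q_3/2$. ∎

The cones $\tau^nO$ miss many positive vectors, but finitely many multiplicative translates of them miss none.

> **Lemma 5.4.** There is a finite set $\mathcal G$ of positive elements such that for every positive $v\in\mathbb Z[\tau]$ we have $gv\in\tau^nO$ for some $g\in\mathcal G$ and $n\ge0$.

*Proof.* The map $\zeta(v)=v^-/v^+$ is multiplicative, and it identifies the rays in the half-space $v^+>0$ with $\mathbb C$. The image of $O$ is open and nonempty, and the image of the integral points is dense. So for each $z$ in the annulus $|\zeta(\tau)|\le|z|\le1$ there is $g\in\mathbb Z[\tau]$ with $g^+>0$ and $\zeta(g)z\in\zeta(O)$. By compactness, finitely many $g$ suffice.

A positive $v\in\mathbb Z[\tau]$ has $0<|\zeta(v)|\le1$. Hence $\zeta(\tau^{-n}v)$ lies in the annulus for some $n\ge0$, and $gv\in\tau^nO$ for one of our $g$. Finally, multiply each $g$ by a large power of $\tau$ to make it positive. ∎

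> **Lemma 5.5.** There are an arboreal relation $B$ and a constant $C\ge1$ such that, for $x\ge1$,
> $$y\le x^2\ \Longrightarrow\ B(x,y)\ \Longrightarrow\ y\le Cx^3.$$

*Proof.* Let $\kappa$ be a large integer. Let $B(x,y)$ say that some positive $v$ has $y\le v_3$ and satisfies $\Theta(gv,\kappa x)$ and $\Theta(g(v+1),\kappa x)$ for all $g\in\mathcal G$.

Suppose $B(x,y)$. By Lemmas 5.4 and 5.3(2), some $q=\tau^{-n}gv$ has positive coordinates less than $2\kappa x$. So $\operatorname{Nm}v\le\operatorname{Nm}q=O(x^3)$, and likewise $\operatorname{Nm}(v+1)=O(x^3)$. One of $|v^-|$ and $|v^-+1|$ is at least $1/2$. Hence $y\le v_3\le v^+=O(x^3)$.

Now suppose $y\le x^2$. The coordinates of $\tau^{-2j}$ are $O((\tau^+)^j)$. We may therefore fix $j_0$ so that, for all $j\ge1$, both $\tau^{j+j_0}$ and $\tau^{j+j_0}+\tau^{-2j}$ are positive, and $v=\tau^{3j+j_0}$ has $v_3\ge(\tau^+)^{3j}$. Take the least $j\ge1$ with $(\tau^+)^j\ge x$. Then $v_3\ge y$, and
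$$gv=\tau^{2j}\cdot g\tau^{j+j_0},\qquad g(v+1)=\tau^{2j}\cdot g(\tau^{j+j_0}+\tau^{-2j}).$$
The second factors are positive, with coordinates $O(x)$ independently of $\kappa$. For large $\kappa$, Lemma 5.3(1) gives $B(x,y)$. ∎

> **Theorem 5.6.** Every recursively enumerable subset of $\mathbb N$ is arboreal.

*Proof.* Let $x>6C$. We claim that $y=x^2$ iff $B(x,y)$ holds and $x+i$ divides $y+ix$ for $i=0,1,2,3$. The forward direction is clear. Conversely, $y-x^2$ is divisible by $\operatorname{lcm}(x,\dots,x+3)\ge x^4/6$, while $|y-x^2|\le Cx^3$.

After shifting $x$ by a constant, we see that the graph of squaring is arboreal. Hence so is the graph of multiplication, and DPRM applies. ∎

## 6. Curves and Dual Arcs

Let $\pi$ be a permutation of $k$ symbols and let $\lambda\in\mathbb N^k$. The associated *interval exchange* cuts the integer interval $[0,\sum\lambda_j)$ into consecutive pieces of lengths $\lambda_j$ and reorders them by $\pi$.

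> **Lemma 6.1.** For some $\pi$, the set $D$ of $\lambda\in\mathbb Z_{>0}^k$ whose exchange is a single cycle is wild.

*Proof.* Given $m$ pairings on $[0,L)$, list them and their inverses as partial maps $\varphi_j$, $j\in\mathbb Z/2m$, with $\varphi_{\bar\jmath}=\varphi_j^{-1}$. Permute $[0,L)\times\mathbb Z/2m$ by sending $(x,j)$ to $(\varphi_j(x),\bar\jmath+1)$ if $x\in\operatorname{dom}\varphi_j$, and to $(x,j+1)$ otherwise.

The cycles of this permutation are the boundary circles of the ribbon graph in which the half-edges at each vertex are ordered by $j$. So the graph is a tree iff it has Euler characteristic $1$, which is a linear condition, and there is a single cycle.

Cut the $j$th copy of $[0,L)$ into the parts before, in and after $\operatorname{dom}\varphi_j$. This exhibits the permutation as an exchange of $6m$ intervals, with a fixed reordering and with lengths linear in the data. Applying Theorem 5.6 to a nonrecursive set shows that the length vectors giving a single cycle form a wild set. By (W1) we may fix which lengths vanish, and we delete those intervals. ∎

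The weights of a connected curve are also the numbers of times it crosses a family of disjoint arcs. We will hold the curve fixed and let the arcs vary. The arcs will become the components of a surface, and the crossing numbers will determine their genera.

Let $K$ be a cell decomposition of a compact oriented surface into polygons with at least two sides. A *normal path* is a simple closed curve or properly embedded arc that avoids the vertices, is transverse to the edges, and meets each polygon in arcs joining distinct sides. Its *length* is its number of points on interior edges.

> **Theorem 6.2.** There are such a $K$, and disjoint pairs $\{e_j,e_j'\}$ of its boundary edges for $1\le j\le m$, with the following properties.
> 1. Every vertex lies on the boundary and meets at most two interior edges. Every boundary circle has at least three edges. The dual graph has no cycle of length at most $4$.
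> 2. The set of $x\in\mathbb N^m$ for which there are disjoint normal arcs from $e_j$ to $e_j'$ of lengths $x_j$ is wild.

*Proof.* **The curve.** Take $\pi$ and $D$ from Lemma 6.1. Form a trivalent train track in which one branch splits into $k$ branches, which merge again in the order $\pi$. Let $\Sigma$ be its oriented ribbon neighborhood. Weights $\lambda\in\mathbb Z_{>0}^k$ give a multicurve $\gamma(\lambda)\subset\Sigma$, which is connected iff $\lambda\in D$.

The arcs dual to the branches cut $\Sigma$ into hexagons. Replace each arc by three parallel copies. Mark a point of $\partial\Sigma$ in each of the two rectangles between the copies, one on the left of the branch and one on the right. Cut off each marked point by a small arc. Let $T$ be the system of all these arcs. It cuts $\Sigma$ into unmarked hexagons with three sides in $T$, and half-disks with one marked point each.

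Pull the strand of $\gamma(\lambda)$ nearest to each marked point until it touches that point. Now $\gamma(\lambda)$ joins distinct $T$-sides in each hexagon, and it consists of two arcs running to the marked point in each half-disk. Its intersection numbers with $T$ are affine functions of $\lambda$.

For $\lambda\in D$, the curve $\gamma(\lambda)$ cuts $\Sigma$ into disks. To see this, note that before pulling it divides each original dual arc into two outer segments and some inner segments. An original hexagon has weights $(w+w',w,w')$. Its complementary pieces are rectangles with two inner segments, one central piece with one inner segment, and two corner pieces with none. Pulling closes off all outer segments.

Each region is therefore either a disk with a side on $\partial\Sigma$, or a closed chain of rectangles. Both boundary circles of a closed chain would be the connected curve $\gamma(\lambda)$. The chain would then close up to a torus inside $\Sigma$, which is impossible.

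**Fixing the type.** Let $\widetilde\Sigma\to\Sigma$ be the fourth iterated mod $2$ homology cover. Each such cover increases the girth of a graph, since embedded cycles do not lift. So every spine of $\Sigma$ has preimage of girth at least $5$.

Lift the marked points. Write $\widetilde T=\{T_1,\dots,T_m\}$ and $\tilde\gamma(\lambda)$ for the preimages of $T$ and $\gamma(\lambda)$, and put $x_j(\lambda)=|T_j\cap\tilde\gamma(\lambda)|$. Subdivide $\partial\widetilde\Sigma$ at the marked points and at further points, so that each circle has at least three edges and each edge contains at most one endpoint of $\widetilde T$. Let $e_j,e_j'$ be the edges containing the endpoints of $T_j$.

For $\lambda\in D$, the arcs of $\tilde\gamma(\lambda)$ between marked points are the interior edges of a cell decomposition satisfying (1). The number of edges is fixed. So only finitely many decompositions $K$ arise, up to homeomorphisms fixing $\partial\widetilde\Sigma$ pointwise.

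Let $D_K$ be the set of $\lambda\in\mathbb Z_{>0}^k$ for which such a homeomorphism carries $\tilde\gamma(\lambda)$ onto the union of the interior edges of $K$. If $\lambda\in D_K$, then $\gamma(\lambda)$ is a union of arcs joining the same pairs of marked points as a connected curve does, so $\lambda\in D$. Thus $D=\bigcup_KD_K$. By (W1) we can fix $K$ with $D_K$ wild.

By (W2), it remains to show that for $\lambda\in\mathbb Z_{>0}^k$, arcs as in (2) with lengths $x_j(\lambda)$ exist iff $\lambda\in D_K$.

**From the curve to arcs.** If $\lambda\in D_K$, transport $\widetilde T$ by the homeomorphism. The resulting arcs have the right endpoints and lengths. They are normal, since otherwise an innermost bigon would give an arc of $\tilde\gamma(\lambda)$ joining a $\widetilde T$-side to itself without touching a marked point.

**From arcs to the curve.** Let $T_j'$ be arcs as in (2) with lengths $x_j(\lambda)$. We may assume that $T_j'$ has the same endpoints as $T_j$. Regular neighborhoods of $\partial\widetilde\Sigma\cup\bigcup T_j'$ and $\partial\widetilde\Sigma\cup\bigcup T_j$ are then homeomorphic relative to $\partial\widetilde\Sigma$. Their complements have the same Euler characteristic and the same number of boundary circles. The second complement is a union of disks, so the first is too. Hence a homeomorphism fixing $\partial\widetilde\Sigma$ takes each $T_j'$ to $T_j$.

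Let $\gamma'$ be the image of the interior edges of $K$. It meets $T_j$ in $x_j(\lambda)$ points. Since the $T_j'$ are normal, the innermost bigon argument shows that no arc of $\gamma'$ avoiding the marked points joins a $\widetilde T$-side to itself. So in each half-disk both strands run to the marked point, and in each hexagon $\gamma'$ is determined by its three intersection numbers. Thus $\gamma'$ is isotopic to $\tilde\gamma(\lambda)$ relative to the boundary, and $\lambda\in D_K$. ∎

## 7. Connecting Arcs to Genus

Let $K$ be any cell decomposition of a compact connected oriented surface into polygons with at least two sides. For each edge $e$, choose a compact connected orientable surface $\Sigma_e$ of positive genus. It has two boundary circles if $e$ is interior, and one otherwise.

Truncate the corners of each polygon $P$ and take the solid torus $P\times S^1$. Attach each $e\times\Sigma_e$ orientably, gluing $e\times\partial\Sigma_e$ to the annuli $e\times S^1$. The result $N(K)$ is a book of $I$-bundles in the sense of [CS].

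A normal path $t$ gives a connected two-sided surface $F_t\subset N(K)$. It has an annulus for each arc of $t$ in a polygon, and a copy of $\Sigma_e$ for each point of $t$ on $e$. The boundary of $N(K)$ has one component $S_v$ for each vertex $v$. It is parallel to $F_{\ell_v}$, where $\ell_v$ is the link of $v$.

> **Lemma 7.1.**
> 1. Up to isotopy, the incompressible surfaces in $N(K)$ are exactly the unions of the $F_t$ over families of disjoint normal paths.
> 2. Gluing a manifold $X_g$ from §2.3 to each $S_v$, in any way, gives a closed hyperbolic manifold in which every $F_t$ is essential.

*Proof.* The manifold $N(K)$ consists of handlebodies glued along incompressible annuli, so it is irreducible. The inclusion of $F_t$ induces an immersion of the underlying graphs of the two graphs of groups, and isomorphisms on all vertex and edge groups. By normal forms it is $\pi_1$-injective.

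Conversely, isotope an incompressible surface to meet the annuli minimally. It meets them in core circles, and its pieces are incompressible. No piece is closed, and none is an annulus parallel into a gluing annulus. The pieces in $P\times S^1$ are therefore annuli joining distinct sides, and the pieces in $e\times\Sigma_e$ are horizontal [Wa, Proposition 3.1]. This proves (1).

In particular, $N(K)$ has incompressible boundary and contains no incompressible torus. The caps $X_g$ are irreducible, $\partial$-irreducible, atoroidal and acylindrical. So the closed manifold is Haken, atoroidal and not Seifert fibered, and $N(K)$ is $\pi_1$-injective in it. Thurston's hyperbolization theorem gives (2). ∎

> **Theorem 7.2.** There are a closed hyperbolic 3-manifold $M$ and an integer $k$ such that the set of genus vectors $(g_1,\dots,g_k)$ of essential surfaces with $k$ ordered components is wild.

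*Proof.* Take $K$ from Theorem 6.2. Give the surfaces $\Sigma_e$ of its $r$ boundary edges the distinct genera $g(e)=3,3^2,\dots,3^r$. Give those of all interior edges the genus $Q=3^{r+1}$.

If $t$ is a normal arc of length $x$ from $e$ to $e'$, then $F_t$ has genus $g(e)+g(e')+Qx$. If $t$ is closed of length $x$, the genus is $1+Qx$. So the genus of $F_t$ determines whether $t$ is an arc, the edges where it ends, and its length. In particular, the $S_v$ have distinct genera. Let $g_0$ be the largest.

Attach the caps one at a time, choosing each gluing by the barrier theorem with bound $g_0$. No manifold involved is an $I$-bundle: the caps are acylindrical, and the others contain connected incompressible surfaces of different genera. Call the result $M$. Incompressible surfaces in the caps are $\partial$-parallel. So, by induction on the caps, every connected essential surface of genus at most $g_0$ in $M$ is isotopic into $N(K)$.

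For $x\in\mathbb N^m$, let $f(x)$ list the genera of all the $S_v$, followed by the numbers $g(e_j)+g(e_j')+Qx_j$. We claim that $f(x)$ is the genus vector of an essential surface iff $x$ lies in the set of Theorem 6.2(2). The theorem then follows from (W2).

If the arcs exist, take their surfaces together with the $S_v$.

Conversely, let $F$ have genus vector $f(x)$. The component listed with the genus of $S_v$ is isotopic to some $F_t$. The arc $t$ has the same end edges as $\ell_v$ and the same length, which is at most $2$. Normal arcs follow reduced paths in the dual graph, and that graph has girth at least $5$. Hence $t$ is normally isotopic to $\ell_v$, and this component is isotopic to $S_v$.

The $S_v$ have distinct genera, so none lies in a product region between another and its copy in $F$. By [Wa, Proposition 5.4] we can therefore perform these isotopies in turn, and assume that $F$ contains $\partial N(K)$.

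Every other component now lies in $N(K)$ or in a cap. Those in caps are $\partial$-parallel, and we replace them by parallel copies in $N(K)$. By Lemma 7.1, these $m$ components come from disjoint normal paths. Their genera show that the $j$th is an arc from $e_j$ to $e_j'$ of length $x_j$. ∎

Combining Theorem 4.2 with Lemma 2.1 and Poincaré duality gives the first part of our main result. Theorem 7.2 gives the second.

> **Theorem 7.3.**
> 1. For every recursively enumerable set $S\subseteq\mathbb Z$ there are a closed orientable hyperbolic 3-manifold $M$ and classes $\alpha,\beta,\delta\in H_2(M;\mathbb Z)$ such that $\alpha+n\delta$ and $\beta$ are represented by disjoint embedded surfaces iff $n\in S$. In particular, there is a fixed $M$ in which no algorithm decides whether two classes have disjoint representatives.
> 2. There are a closed orientable hyperbolic 3-manifold $M$ and an integer $k$ for which no algorithm decides, given a system of linear inequalities and congruences in $g_1,\dots,g_k$, whether $M$ contains an essential surface with $k$ components whose genera satisfy it.

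*Proof of Corollary 1.1.* Take $M$ from part (1), with $S$ nonrecursive. By [Oe1], finitely many branched surfaces carry all essential surfaces in $M$ and carry only injective ones. Since $M$ is hyperbolic, $-\chi$ is proper on their cones. So one can list the essential surfaces with $-\chi$ below any given bound, together with the classes of their components. A computable bound would therefore decide membership in $S$. ∎

*Proof of Corollary 1.2.* Cap off $\Sigma$ from Section 6 with disks, and let $K$ be the triangulation dual to the train track. The product of the train track with $S^1$, with $\Sigma_e$ inserted along each branch, is a branched surface in $N(K)$. By Lemma 7.1 it carries only essential surfaces in a closed hyperbolic manifold. The surface with positive weights $\lambda$ is connected iff $\gamma(\lambda)$ is. Now apply Lemma 6.1 and (W2). ∎

The number $k$ and the Betti numbers in these examples are large, and we have not tried to minimize them. Our results do not address the count of connected surfaces by genus alone. It is also natural to ask whether every closed hyperbolic 3-manifold has a finite cover in which disjointness of homology classes is undecidable.

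## 8. Appendix

We use the notation of Section 3. Let $\Phi$ be the free group of rank four, with commutator subgroup $\Phi'$. We regard a pair of frames as a homomorphism $\Phi\to SL_2(\mathbb Z[[\varepsilon]])$.

> **Claim 8.1.** Only scalars commute with a frame. There is a finite set $\Omega\subset\Phi'$ such that two pairs of frames $X,X'$ with equal traces on $\Omega$ are conjugate in $GL_2(\mathbb K)$.

*Proof.* Let $(A,B)$ be a frame, and put $C=[A,B]$. Then
$$C-I=\varepsilon^2(E_{11}-E_{22})+O(\varepsilon^3),$$
$$ACA^{-1}-C=-2\varepsilon^3E_{12}+O(\varepsilon^4),\qquad BCB^{-1}-C=2\varepsilon^3E_{21}+O(\varepsilon^4).$$
Together with $I$, these matrices span $M_2(\mathbb K)$. So the commutator subgroup of $\langle A,B\rangle$ spans $M_2(\mathbb K)$, which proves the first assertion.

The functions $\operatorname{tr}X(\omega)-\operatorname{tr}X'(\omega)$, for $\omega\in\Phi'$, are polynomials on $(SL_2)^8$. By Hilbert's basis theorem, those indexed by some finite set $\Omega$ generate the same ideal. Equal traces on $\Omega$ thus imply equal traces on $\Phi'$.

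Both $X$ and $X'$ map the group algebra $\mathbb K[\Phi']$ onto $M_2(\mathbb K)$. Each kernel is the radical of the trace form, so the kernels agree. By Skolem–Noether there is $U$ with $X'=UXU^{-1}$ on $\Phi'$.

For $x\in\Phi$, normality of $\Phi'$ shows that $X'(x)^{-1}UX(x)U^{-1}$ commutes with $X'(\Phi')$. It is therefore a scalar of determinant $1$, hence $\pm I$. The sign is positive because $X(x)$ and $X'(x)$ both have trace congruent to $2$ modulo $\varepsilon$. ∎

> **Claim 8.2.** The group $(\mathcal V,h)$ is a plane group, and it contains every element of $PGL_2(\mathbb K)$ that conjugates one frame to another.

*Proof.* Rescaling changes $U_1$ by a scalar matrix, and first-order terms add under multiplication. So $h$ is a well-defined homomorphism.

If $U,V\in\mathcal V$ commute, then $UVU^{-1}V^{-1}=I+\varepsilon^2(U_1V_1-V_1U_1)+O(\varepsilon^3)$ is scalar. The traceless matrix $U_1V_1-V_1U_1$ therefore vanishes. Its upper left entry is $\det(h(U),h(V))$, so $h(U)$ and $h(V)$ are parallel.

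Now suppose $UA=A'U$ and $UB=B'U$ for frames $(A,B)$ and $(A',B')$. Scale so that $U=U_0+\varepsilon U_1+\cdots$ with $U_0\ne0$. The coefficients of $\varepsilon$ show that $U_0$ commutes with $E_{12}$ and $E_{21}$, so we may take $U_0=I$. The coefficients of $\varepsilon^2$ then show that $U_1E_{12}-E_{12}U_1$ and $U_1E_{21}-E_{21}U_1$ are integer matrices. Their diagonal entries are $\pm(U_1)_{21}$ and $\pm(U_1)_{12}$ respectively. Hence $U\in\mathcal V$. ∎
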